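\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{conj}{Conjecture}
\makeatletter\let\c@equation\c@thm\makeatother
\renewcommand{\theequation}{\thethm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\SA}{\mathcal A}
\newcommand{\SC}{\mathcal C}
\newcommand{\SE}{\mathcal E}
\newcommand{\SF}{\mathcal F}
\newcommand{\G}{\Gamma}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\sign}{\operatorname{sign}}

\begin{document}

\title{Cable knots and $\rho$-invariants of Heisenberg covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study linear relations in the topological concordance group among cable knots with arbitrary companions. If a connected sum of cables is slice, or merely $(2.5)$-solvable, then the summands that are not algebraically slice cancel two at a time in the algebraic concordance group, and the cabling parameters of two such summands satisfy $pq=-p'q'$. For iterated cables of a fixed depth, whose innermost cabling has $|q|\ge2$, all the outer parameters must match as well. Nothing is assumed about the companions. The proof uses $\rho$-invariants of finite Heisenberg covers. The contribution of the companions cannot be computed, and we eliminate it by a Fourier transform over the center of the Heisenberg group.
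\end{abstract}
\maketitle

\section{Introduction}

Cochran, Orr and Teichner \cite{COT} filter the topological knot concordance group $\SC$ by the subgroups of $(h)$-solvable knots,
$$
\cdots\subseteq\SF_{2.5}\subseteq\SF_2\subseteq\cdots\subseteq\SF_{0.5}\subseteq\SF_0\subseteq\SC .
$$
The quotient $\SC/\SF_{0.5}$ is Levine's algebraic concordance group $\SA$. Cochran and Teichner \cite{CT} used von Neumann $\rho$-invariants to show that the filtration never stabilizes. Their knots are built for the purpose, with one ingredient whose signature is large enough to dominate everything else. Here we use the same circle of ideas to find out which relations hold in a family of knots that is given in advance, namely the family of all cables.

For coprime integers $p\geq2$ and $q$, let $J_{p,q}$ be the $(p,q)$-cable of the knot $J$. It winds $p$ times along $J$. The torus knots $T_{p,q}$ are the cables of the unknot, and $-(J_{p,q})=(-J)_{p,-q}$. In $\SA$, cables satisfy a great many relations.

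\begin{prop}\cite{Lit,LM2}\label{prop:old}
The class of $J_{p,q}$ in $\SA$ is the sum of the class of $T_{p,q}$ and a term that depends only on $p$ and, additively, on the class $[J]\in\SA$. In particular the knot
\begin{equation}\label{eq:LM}
J_{p,q}\ \#\ {-J_{p,q'}}\ \#\ J'_{p,q'}\ \#\ {-J'_{p,q}}
\end{equation}
is always algebraically slice.
\end{prop}

We prove that the only such relations that can lift to $\SC$ are those made up of two-term relations. The statement allows extra summands of small genus, and for this we need one piece of notation. Let $H(K)$ be the first rational cohomology of the infinite cyclic cover of the exterior of $K$, with its skew cup product form and its covering translation $t$. Let $d(K)$ be the least dimension of $I^\perp/I$, where $I\subset H(K)$ is $t$-invariant and isotropic. Then $d(K)=0$ exactly when $K$ is algebraically slice.

\begin{thm}\label{thm:main}
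Let $K_i=(J_i)_{p_i,q_i}$, $1\le i\le n$, be cables of arbitrary knots $J_i$, and let $L_1,\dots,L_s$ be arbitrary knots, $s\ge0$. Suppose that
$$
K_1\#\cdots\#K_n\#L_1\#\cdots\#L_s
$$
is $(2.5)$-solvable, for instance topologically slice. Then there is a collection of disjoint pairs $\{i,j\}\subset\{1,\dots,n\}$ such that
\begin{enumerate}
\item every $i$ with $d(K_i)>\max\{0,\deg\Delta_{L_1},\dots,\deg\Delta_{L_s}\}$ belongs to a pair;
\item for each pair, $p_iq_i=-p_jq_j$ and $K_i\#K_j$ is algebraically slice.
\end{enumerate}
\end{thm}

For iterated cables more of the parameters are determined. We list the innermost cabling first.

\begin{thm}\label{thm:iterated}
Fix $k\geq1$ and let $K_i=(J_i)_{p_{i1},q_{i1};\dots;p_{ik},q_{ik}}$ be $k$-fold cables of arbitrary knots, with $|q_{i1}|\ge2$. If $K_1\#\cdots\#K_n$ is $(2.5)$-solvable, then the indices can be partitioned into pairs $\{i,j\}$ such that $K_i\#K_j$ is algebraically slice and
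$$
p_{i1}q_{i1}=-p_{j1}q_{j1},\qquad (p_{il},q_{il})=(p_{jl},-q_{jl})\quad\text{for }2\le l\le k .
$$
\end{thm}

The innermost pair of parameters cannot be determined completely, since $T_{p,q}=T_{q,p}$.

\begin{cor}\label{cor:main}
The following hold in $\SC/\SF_{2.5}$, and hence in the topological and smooth concordance groups.
\begin{enumerate}
\item A family of cables with $q>0$ is linearly independent, provided that none is algebraically slice and that no two have both the same product $pq$ and the same class in $\SA$.
\item For fixed coprime $p,q\ge2$, the cables $(J_i)_{p,q}$ are linearly independent whenever the classes $p[J_i]\in\SA$ are distinct.
\item The knot \eqref{eq:LM} has infinite order whenever $q,q'$ are distinct and positive and $p[J]\ne p[J']$.
\item No nonzero multiple of a nontrivial torus knot lies in the subgroup generated by the knots of smaller genus.
\end{enumerate}
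\end{cor}

Since $\SA$ has no odd torsion \cite{Lev}, part (2) says for odd $p$ that a single cabling operator turns any set of representatives of $\SA$ into a linearly independent set.

Earlier results of this kind restrict the companions. Litherland \cite{Lit} proved that positive torus knots are independent. Livingston and Melvin \cite{LM1} used \eqref{eq:LM} to show that abelian invariants cannot answer Rudolph's question \cite{Ru} on the independence of algebraic knots. Hedden, Kirk and Livingston \cite{HKL} and Conway, Kim and Politarczyk \cite{CKP} used Casson--Gordon invariants to prove independence for families of iterated torus knots satisfying arithmetic conditions. Davis, Park and Ray \cite{DPR} constructed particular knots with independent cables. For certain fibered companions, Miyazaki \cite{Miy} and Hom and Park \cite{HP} showed that sums such as \eqref{eq:LM} are not \emph{ribbon}, and the difficulty of showing that they are not slice is pointed out in \cite{HP}. Algebraic knots are one special case of part (1): they are cables with $p,q\ge2$, and distinct ones are not algebraically concordant \cite{Le}.

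There are two obstacles to allowing arbitrary companions. The first is familiar: an obstruction has to be evaluated for every possible Lagrangian of the Alexander module, and a Lagrangian may mix all the summands. The second is that the $\rho$-invariants of the companions are unknown. In \cite{CT} the unknown terms are bounded by the Cheeger--Gromov estimate and then overwhelmed. That is impossible here, because the terms we can compute are of size $1/pq$. We show instead that the known and the unknown terms occur at different frequencies.

\subsection*{Outline of the proof of Theorem~\ref{thm:main}}
Let $W$ be a $(2.5)$-solution for the connected sum. The commutator subgroup of $\pi_1W$ maps to a Heisenberg group, in such a way that the longitude of each $K_i$ goes to a central element $\Om_i$. After reduction modulo a large prime $r$, each linear form $\psi$ on the center gives a unitary representation $V_\psi$. The $\rho$-invariant of the $m$-fold cyclic branched cover, twisted by $V_\psi$, stays bounded as $m\to\infty$ (Theorem~\ref{thm:bounded}).

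On the other hand, up to a bounded error this invariant is a sum of terms coming from the companions and of one term
$$
\pm\frac{2m}{p_iq_i}\,\theta_i(1-\theta_i),\qquad \theta_i=\psi(\Om_i)/r\in[0,1),
$$
for each cable (Proposition~\ref{prop:cable}). We take the Fourier coefficient at $\Om_i$ of this function of $\psi$. The key point is that no companion contributes to that coefficient, whatever the Lagrangian may be (Theorem~\ref{thm:separation}). The reason is that the Alexander module of a companion is moved by $t$, while $\Om_i$ is fixed. So the term of $K_i$ has to be cancelled by the term of another cable, and this produces the pairs.

\medskip
These results fall short of a classification. They say nothing about cables that are algebraically slice, and they do not show that paired cables are concordant. We expect the following.

\begin{conj}
For $s=0$, the pairs in Theorem~\ref{thm:main} can be chosen so that each $K_i\#K_j$ is topologically slice whenever the whole sum is.
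\end{conj}

Section~\ref{sec:rho} recalls what we need about $\rho$-invariants and proves the cabling formula. Section~\ref{sec:heis} constructs the Heisenberg covers. In Section~\ref{sec:main} we deduce the results above from Theorem~\ref{thm:separation}. That theorem is proved in Section~\ref{sec:proof}, after a review of Alexander modules in Section~\ref{sec:alex}.

\medskip
\noindent{\em Sources}: The control of homology in covers of prime power order, and its use in signature obstructions, go back to Casson and Gordon \cite{CG2}. Nonabelian versions are due to Levine \cite{Lev2} and Cha \cite{Cha}, and Theorem~\ref{thm:bounded} is a variant of these and of \cite[Theorem 4.2]{COT}. Higher-order $\rho$-invariants of powers of Dehn twists were studied by Cochran, Harvey and Horn \cite{CHH}. Our pairing is modelled on McCullough's theorem \cite{McC} that, when a product of disjoint Dehn twists extends over a $3$-manifold, each twisting curve bounds a disk or cobounds an annulus with another.

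\section{$\rho$-invariants of cyclic covers}\label{sec:rho}

\subsection*{Signature defects}
Let $Y$ be a closed oriented $3$-manifold and $V$ a finite-dimensional unitary representation of $\pi_1Y$. We normalize the invariant of Atiyah, Patodi and Singer \cite{APS} so that
\begin{equation}\label{eq:rho}
\rho(Y;V)=\frac{\sigma(X;V)}{\dim V}-\sigma(X)
\end{equation}
whenever $Y=\partial X$ and $V$ extends over the compact oriented $4$-manifold $X$. The formula also holds for topological $X$, because smooth and topological bordism agree rationally in dimension four. For the regular representation of a finite group, $\rho$ is the von Neumann $\rho$-invariant of \cite[Section 2]{CT}. Applying \eqref{eq:rho} to $1$-handles shows that $\rho$ is additive under connected sum and vanishes on $S^1\times S^2$.

Let $b$ be the function of period one with $b(\theta)=\theta(1-\theta)$ on $[0,1]$. It is even. Suppose that $Y_n$ is obtained by $n$-surgery on the unknot, $n\neq0$, and that the meridian acts on $V$ by the scalar $e^{2\pi i\theta}$. By \cite[Lemma 3.1]{CG1},
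\begin{equation}\label{eq:lens}
\rho(Y_n;V)=\pm\big(2n\,b(\theta)-\sign n\big)\qquad\text{for }\theta\notin\Z ,
\end{equation}
with a universal sign. For $\theta\in\Z$ the invariant is zero.

\begin{lem}\label{lem:fill}
There is a universal sign $\epsilon=\pm1$ with the following property. Let $X$ be a compact oriented $3$-manifold with torus boundary, and let $\alpha,\lambda$ be a basis of $H_1(\partial X)$, oriented like the meridian and longitude of a knot. Let $V$ be a unitary representation of $\pi_1X$ on which $\alpha$ acts trivially and $\lambda$ acts by $e^{2\pi i\theta}$. If $n\theta\in\Z$, then the Dehn fillings of $X$ satisfy
$$
\big|\rho(X(\alpha+n\lambda);V)-\rho(X(\alpha);V)-2\epsilon n\,b(\theta)\big|\le3 .
$$
If $\theta\in\Z$, then $|\rho(X(\lambda);V)-\rho(X(\alpha);V)|\le2$.
\end{lem}

\begin{proof}
Let $\beta$ be $\alpha+n\lambda$, with $n\ne0$, or $\lambda$. Let $Y$ be the union of two solid tori with meridians $\alpha$ and $\beta$. In the first case $Y$ is a circle bundle over $S^2$ with fiber $\lambda$. It is $Y_n$, up to an orientation that depends only on conventions, and $\lambda$ is the meridian of the unknot. In the second case $Y=S^3$.

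Glue $X(\alpha)\times I$ to $Y\times I$ along the solid tori with meridian $\alpha$ in their top boundaries. The result $Q$ is a cobordism from $X(\alpha)\sqcup Y$ to $X(\beta)$, and $V$ extends over it. By Mayer--Vietoris, the quotient of $H_2(Q;V)$ by classes from the boundary embeds in $H_1(S^1\times D^2;V)$. Hence $|\sigma(Q;V)|\le\dim V$, and likewise $|\sigma(Q)|\le1$. Now apply \eqref{eq:rho} and \eqref{eq:lens}.
\end{proof}

\subsection*{Branched covers of cables}
Let $K$ be a knot with exterior $E_K$, group $\pi_K$, meridian $\mu$ and longitude $\lambda$. Write $\pi_K'$ for the commutator subgroup and $\Sigma_m(K)$ for the $m$-fold cyclic branched cover. Let $\phi:\pi_K\to\Theta$ be a homomorphism to a finite group. Let $G$ be a normal subgroup of $\Theta$ that contains $\phi(\pi_K')$, and let $V$ be a unitary representation of $G$.

If $|\Theta|$ divides $m$, then $\phi(\mu^m)=1$, so $\phi$ induces a homomorphism $\pi_1\Sigma_m(K)\to G$. We set
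$$
\rho_m(K,\phi)=\rho(\Sigma_m(K);V).
$$
Since $\pi_K'$ maps onto $\pi_1\Sigma_m(K)$, this number depends only on $m$ and on the isomorphism class of $V$ as a representation of $\pi_K'$. It is additive under connected sum. From now on $O(1)$ denotes a quantity that remains bounded as $m$ grows, all other data being fixed.

\begin{prop}\label{prop:cable}
Let $K=J_{p,q}$. For $0\le a<p$ define $\phi_a:\pi_J\to\Theta$ by $\phi_a(\gamma)=\phi(\mu^a\gamma\mu^{-a})$. Suppose that $\phi(\lambda)$ acts on $V$ by $e^{2\pi i\theta}$ and that $\phi_a(\lambda_J)$ acts by $e^{2\pi i\theta_a}$. Then, for $m$ divisible by $pq|\Theta|$,
$$
\rho_m(K,\phi)=\sum_{a}\rho_{m/p}(J,\phi_a)-2\epsilon m\Big(\frac{b(\theta)}{pq}-\frac1q\sum_a b(\theta_a)\Big)+O(1).
$$
\end{prop}

\begin{proof}
The exterior $E_K$ is the union of $E_J$ and a cable space. The cable space is Seifert fibered, and its regular fiber has slope $pq\mu+\lambda$ on the outer torus and $q\mu_J+p\lambda_J$ on the inner torus. It also fibers over the circle, with monodromy of order $p|q|$. The fiber $S$ of this fibration has one outer and $p$ inner boundary circles.

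The $m$-fold cyclic cover $X$ of $E_K$ is therefore the union of $S\times S^1$ and $p$ copies $X_a$ of the $(m/p)$-fold cover of $E_J$. On $X_a$ the representation is the one given by $\phi_a$. In terms of the lifted meridians, the circle factor has slope
$$
\beta=\tilde\mu+\frac m{pq}\lambda\ \text{ on }\partial X,\qquad
\beta_a=\tilde\mu_J+\frac mq\lambda_J\ \text{ on }\partial X_a .
$$
These slopes act trivially on $V$ by our choice of $m$.

In $X(\beta)$, each arc of $S$ with both ends on the outer circle gives a sphere. Cutting along such spheres shows that $X(\beta)$ is the connected sum of the $X_a(\beta_a)$ and of some copies of $S^1\times S^2$. Thus $\rho(X(\beta);V)=\sum_a\rho(X_a(\beta_a);V)$. Apply Lemma~\ref{lem:fill} to each term.
\end{proof}

\section{Heisenberg covers of a $(2.5)$-solution}\label{sec:heis}

Let $K$ be $(2.5)$-solvable, and let $M$ be its $0$-surgery. Then $M$ bounds a \emph{$(2.5)$-solution} $W$ \cite{COT}, \cite[Section 4]{CT}. Put $\G=\pi_1W$ and let $W^{(j)}$ be the cover corresponding to the derived subgroup $\G^{(j)}$. We use the following parts of the definition. The inclusion induces an isomorphism $H_1(M)\cong H_1(W)\cong\Z$. There are classes $\ell_1,\dots,\ell_g\in H_2(W^{(3)})$ and $d_1,\dots,d_g\in H_2(W^{(2)})$ whose images form a basis of $H_2(W)$. The equivariant intersection form vanishes on the $\ell_i$. The exterior of a slice disk is an example with $g=0$.

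Write $t\in\G$ for the meridian, so that $\G=\G'\rtimes\langle t\rangle$.

Call a complex number \emph{special} if it is a root of unity whose order is a prime power or $1$. A polynomial $\delta\in\Z[t^{\pm1}]$ with $\delta(1)=\pm1$ has no special root, because the minimal polynomial of a special number takes a prime value or $0$ at $t=1$. On a finite-dimensional $\Q[t^{\pm1}]$-module, let $\pr$ be the projection onto the sum of the generalized eigenspaces with special eigenvalues. It is a rational polynomial in $t$ and it commutes with module maps. Set
$$
B=H_1(\G';\Q),\qquad Z=\pr(\Lambda^2B).
$$

\begin{lem}\label{lem:eigen}
The space $B$ is finite-dimensional and has no special eigenvalue. The composition $H_2(\G')\to H_2(B)=\Lambda^2B\xrightarrow{\pr}Z$ is zero.
\end{lem}

\begin{proof}
By Nakayama's lemma, a finitely generated $\Z[t^{\pm1}]$-module on which $t-1$ is onto is killed by some $\delta$ with $\delta(1)=1$. The Wang sequence of the infinite cyclic cover $W^{(1)}$ shows that this applies to $H_1(W^{(1)})$. It also applies to the quotient of $H_2(W^{(1)})$ by the submodule that the $\ell_i$ and $d_i$ generate, since these classes generate $H_2(W)$. That submodule comes from $W^{(2)}$, so it dies in $H_2(B)$. As $H_2(W^{(1)})$ maps onto $H_2(\G')$, the image of $H_2(\G')$ in $\Lambda^2B$ is killed by a polynomial $\delta$ that is invertible on $Z$.
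\end{proof}

Let $N$ be the set $B\times Z$ with the product
$$
(x,z)(x',z')=\big(x+x',\ z+z'+\tfrac12\pr(x\wedge x')\big).
$$
This is a Heisenberg group. The subgroup $Z$ is central, the commutator of $(x,z)$ and $(x',z')$ is $\pr(x\wedge x')$, and $t$ acts by automorphisms.

\begin{prop}\label{prop:lift}
The natural map $\G'\to B$ lifts to a $t$-equivariant homomorphism $f:\G'\to N$.
\end{prop}

\begin{proof}
The obstruction to lifting lies in $H^2(\G';Z)=\Hom(H_2(\G'),Z)$, and it is the composition in Lemma~\ref{lem:eigen}. So lifts exist. They form an affine space over $\Hom_\Q(B,Z)$, on which $t$ acts. Since $B$ and $Z$ have no common eigenvalue, the linear part of this action does not have eigenvalue $1$. Hence the action has a fixed point.
\end{proof}

The group $\G'$ is generated by the $t$-conjugates of finitely many elements. Choose bases of $B$ and $Z$. Choose a ring $R=\Z[1/n_0]$ that contains the matrix entries of $t^{\pm1}$ and of $\frac12\pr(x\wedge x')$, and the coordinates of the images under $f$ of those finitely many elements. Then $f$ takes values in the $t$-invariant subgroup $B_R\times Z_R$ of points with coordinates in $R$.

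Let $r$ be a prime not dividing $n_0$. Reduction modulo $r$ gives a finite $r$-group $G$ with central subgroup $Z_r=Z_R/rZ_R$. If $m_0$ is the order of $t$ on $G$, we obtain homomorphisms
$$
\G\longrightarrow G\rtimes\Z\longrightarrow\Theta=G\rtimes\Z/m_0 .
$$
Let $\phi:\pi_K\to\Theta$ be the resulting map. For a linear form $\psi:Z_r\to\Z/r$, let $V_\psi$ be the representation of $G$ induced from the character $e^{2\pi i\psi/r}$ of $Z_r$. The group $Z_r$ acts on $V_\psi$ through that character, and the trace of $V_\psi$ vanishes outside $Z_r$.

\begin{thm}\label{thm:bounded}
For every unitary representation $V$ of $G$, we have $\rho_m(K,\phi)=O(1)$ as $m$ runs through the multiples of $|\Theta|$.
\end{thm}

\begin{proof}
Let $W_m$ and $M_m$ be the $m$-fold cyclic covers. For $m$ divisible by $m_0$, the group $\pi_1W_m$ maps to $G$, with $t^m\mapsto1$. By the last part of Lemma~\ref{lem:fill} it is enough to bound $\rho(M_m;V)$. By \eqref{eq:rho} it is then enough to bound $\sigma(W_m;V)$ for every $V$, including the trivial one.

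Put $s=t^{m_0}$, so that $G\times\langle s\rangle$ has index $m_0$ in $G\rtimes\Z$. Let $C$ be a finite complex of free $\Z[G\times\langle s\rangle]$-modules. We claim that
\begin{equation}\label{eq:pgroup}
H_i(C\otimes\F_r(s))=0\quad\Longrightarrow\quad H_i(C\otimes(V\otimes\C(s)))=0,
\end{equation}
where $G$ acts trivially on $\F_r(s)$. Indeed, $\F_r[G]$ has a filtration with trivial quotients, so $H_i$ vanishes with coefficients in $\F_r(s)[G]$. Ranks of matrices over $\Z[s^{\pm1}]$ can only increase on passing from $\F_r(s)$ to $\C(s)$, so $H_i$ vanishes with coefficients in $\C(s)[G]$. Finally $V$ is a summand of a multiple of $\C[G]$.

The group $\G^{(3)}$ dies in $G\rtimes\Z$, so the $\ell_i$ define classes in $H_2(W;\Z[G\rtimes\Z])$. Consider three complexes with coefficients in $\Z[G\rtimes\Z]$: that of $M$, that of $W$, and the complex $C'$ obtained from that of $W$ by adding $g$ generators in degree $3$ that kill the $\ell_i$. For these complexes the left side of \eqref{eq:pgroup} is homology with coefficients in $\F_r(t)$. The meridian circle is acyclic over $\F_r(t)$, so the dimension of that homology is at most the dimension of the $\F_r$-homology relative to the meridian. For $W$ and for $C'$ the latter vanishes outside degree $2$. For $M$ it vanishes in degrees $0$ and $1$, so $M$ is $\F_r(t)$-acyclic by duality.

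By \eqref{eq:pgroup}, the same vanishing holds with coefficients in $V\otimes\C(s)$. It therefore holds with coefficients in $V_z$, the representation $V$ with $s$ acting by $z$, for all but finitely many $z\in S^1$. For such $z$, the intersection form on $H_2(W_{m_0};V_z)$ is nonsingular. Its rank is $2gm_0\dim V$, since $\chi(W)=2g$. Because $H_3$ of $C'$ vanishes, the $\ell_i$ span a subspace of dimension $gm_0\dim V$, and this subspace is isotropic. So $\sigma(W_{m_0};V_z)=0$. The theorem follows from the formula
$$
\sigma(W_{km_0};V)=\sum_{z^k=1}\sigma(W_{m_0};V_z).\qedhere
$$
\end{proof}

We next describe $V_\psi$ on a companion. For any knot $L$ put $A(L)=H_1(\pi_L';\Q)$. A Seifert surface expresses the longitude as $\lambda_L=\prod[a_i,b_i]$ with $a_i,b_i\in\pi_L'$, and we set
$$
\om_L=\sum a_i\wedge b_i\in\Lambda^2A(L).
$$
Suppose that $E_L$ is embedded in $E_K$, and that its meridian has linking number $w\ge1$ with $K$. Let $U\subset B$ be the image of $A(L)$, and let
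$$
Y=\pr(\Lambda^2U)\subset Z,\qquad \Om=\pr(\text{image of }\om_L)\in Y .
$$
Then $f(\lambda_L)=(0,\Om)$. The meridian of $L$ acts on $B$ and on $Z$ as $t^w$ does, so both $Y$ and $\Om$ are $t^w$-invariant. The \emph{reduction} of a subspace $Y\subset Z$ means the image of $Y\cap Z_R$ in $Z_r$.

\begin{lem}\label{lem:companion}
For all but finitely many primes $r$, the isomorphism class of $V_\psi$ as a representation of $\pi_L'$ depends only on the restriction of $\psi$ to the reduction of $Y$.
\end{lem}

\begin{proof}
The quotient of the subgroup $U\times Z\subset N$ by $Y$ is the vector group $U\oplus Z/Y$. So $f$ induces a linear map $(\iota,\tau):A(L)\to U\oplus Z/Y$. The restriction of $\tau$ to $\ker\iota$ intertwines the action of the meridian of $L$ with the action of $t^w$. The eigenvalues of the former are roots of $\Delta_L$, so none is special. The eigenvalues of the latter are all special. Hence $\tau$ vanishes on $\ker\iota$, and there is a linear map $h:U\to Z$ such that
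$$
f(\pi_L')\subset\{(x,z)\mid x\in U,\ z-h(x)\in Y\}.
$$
Enlarge $n_0$ so that $h(U\cap B_R)\subset Z_R$. If $(x,z)\in f(\pi_L')$ and $x\in rB_R$, then $h(x)\in rZ_R$, so the class of $z$ in $Z_r$ lies in the reduction of $Y$. Thus the image of $\pi_L'$ in $G$ meets $Z_r$ inside that reduction. The claim now follows from the description of the trace of $V_\psi$.
\end{proof}

If $\pi_L$ is conjugated by an element of $\G$ whose linking number with $K$ is $a$, then $Y$ and $\Om$ are replaced by $t^aY$ and $t^a\Om$.

\section{Sums of cables that are not $(2.5)$-solvable}\label{sec:main}

In this section we prove the results of the introduction, assuming Theorem~\ref{thm:separation}. We keep the notation of Section~\ref{sec:heis}. The $(2.5)$-solvable knot $K$ is now a connected sum, and each summand is presented as an iterated cable
$$
K^{(0)},\qquad K^{(j)}=(K^{(j-1)})_{p_j,q_j}\quad(1\le j\le k).
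$$
The summand itself is $K^{(k)}$. The depth $k\ge0$ may depend on the summand, and the knot $K^{(0)}$ is arbitrary.

A \emph{stage} $x$ consists of a summand and an index $j$. It is a \emph{seed} if $j=0$, a \emph{cable stage} if $j\geq1$, and a \emph{top stage} if $j=k$. Its knot is $K_x=K^{(j)}$ and its \emph{winding number} is $w_x=p_{j+1}\cdots p_k$. Different stages of one summand have different winding numbers. The exterior of $K_x$ lies in $E_K$, so we have $\om_x$, $Y_x$ and $\Om_x$ as above. The \emph{twist} of a cable stage is
$$
n_x=\frac1{p_kq_k}\quad(j=k),\qquad n_x=\frac1{p_jq_j}-\frac{p_{j+1}}{q_{j+1}}\quad(j<k).
$$
It is never zero, since $p_{j+1}\ge2$ is prime to $q_{j+1}$.

Call $x$ \emph{essential} if $\sum_{a\in\Z/w_x}t^a\om_x$ has nonzero image in $\Lambda^2B$. That image is $t$-invariant, so it equals $\sum_a t^a\Om_x$. In particular an essential stage has $\Om_x\neq0$.

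The argument rests on two theorems. The first is linear algebra, and the second is where the $\rho$-invariants enter.

\begin{thm}\label{thm:separation}
Let $x$ be a cable stage.
\begin{enumerate}
\item If $x$ is essential and $\Om_x\in t^aY_y$ for some stage $y$ and some $a$, then $w_y$ divides $w_x$.
\item Suppose that $x$ is essential and that $\Om_x\in\Q\,t^a\Om_y$ for a cable stage $y$. Then either $y=x$ and $t^a\Om_x=\Om_x$, or $y$ belongs to another summand, $w_y=w_x$ and $t^a\Om_y=-\Om_x$. There is at most one $y$ of the second kind. It is essential, and we call it the \emph{partner} of $x$.
\item Suppose that the top stages of two summands are partners. Then the sum of these two summands is algebraically slice. If $x$ is an essential stage of one of them and $y$ is a stage of a third summand, then $\Om_x\notin t^aY_y$ for all $a$.
\item If $w_x[K_x]\ne0$ in $\SA$, then $x$ is essential.
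\item If $x$ is a top stage and $y$ is a summand of depth $0$ with $\deg\Delta_{K_y}<d(K_x)$, then $\Om_x\notin Y_y$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:cancel}
Let $x$ be an essential cable stage such that $\Om_x\notin t^aY_y$ for all seeds $y$ and all $a$. Then $x$ has a partner $x'$, and $n_x+n_{x'}=0$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Present each $K_i$ with depth $1$ and each $L_j$ with depth $0$. Take as pairs the top stages of the $K_i$ that are partners and have opposite twists. They are disjoint by part (2) of Theorem~\ref{thm:separation}. For such a pair $p_iq_i=-p_jq_j$, and $K_i\#K_j$ is algebraically slice by part (3).

Let $x$ be the top stage of a cable $K_i$ that satisfies the inequality in Theorem~\ref{thm:main}. It is essential by part (4). The seeds $J_l$ have winding number at least $2$, while $w_x=1$. So parts (1) and (5) show that Theorem~\ref{thm:cancel} applies, and $x$ belongs to a pair.
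\end{proof}

We record two facts about algebraic concordance, which are proved in Section~\ref{sec:alex}.

\begin{lem}\label{lem:alg}
If $|q|\ge2$, or if the signature function of $J$ is not almost everywhere zero, then the signature function of $J_{p,q}$ is not almost everywhere zero. In that case $J_{p,q}$ has infinite order in $\SA$. If $J_{p,q}$ and $J'_{p,q}$ are algebraically concordant, then $p[J]=p[J']$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:iterated}]
Present every summand with depth $k$. By Lemma~\ref{lem:alg} and part (4) of Theorem~\ref{thm:separation}, all cable stages are essential. As in the previous proof, the top stages fall into pairs of partners with opposite twists, and each pair has algebraically slice sum.

Fix a pair. Write $p_j,q_j,w_j,n_j$ for the data of one summand and $p_j',q_j',w_j',n_j'$ for those of the other. We know that $w_k=w_k'$ and $p_kq_k=-p_k'q_k'$. Let $1\le j<k$, and suppose that $w_{j+1}=w_{j+1}'$ and $p_{j+1}q_{j+1}=-p_{j+1}'q_{j+1}'$. By symmetry we may assume that $w_j\le w_j'$. Let $x$ be stage $j$ of the first summand.

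The seeds of our two summands have winding numbers greater than $w_j$. By parts (1) and (3), Theorem~\ref{thm:cancel} applies to $x$, and the partner of $x$ lies in the second summand. That partner has winding number $w_j$. Since $w_{j+1}'<w_j\le w_j'$, it must be stage $j$, and $w_j=w_j'$. Therefore $p_{j+1}=p_{j+1}'$ and $q_{j+1}=-q_{j+1}'$. The equation $n_j+n_j'=0$ now reads $p_jq_j=-p_j'q_j'$. The theorem follows by descending induction on $j$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For (1), write a nontrivial relation $\sum a_iK_i\in\SF_{2.5}$ as a connected sum of copies of the $K_i$ with $a_i>0$ and copies of the $-K_j$ with $a_j<0$. A pair given by Theorem~\ref{thm:main} consists of some $K_i$ and some $-K_j$. These have the same $|pq|$, and $[K_i]=[K_j]$ with $i\ne j$. This contradicts the hypothesis. Part (2) follows from (1) and Lemma~\ref{lem:alg}.

In (3), the knots $J_{p,q}$ and $J'_{p,q}$ are not algebraically concordant, so one of them is not algebraically slice. In a nonzero multiple of \eqref{eq:LM}, a copy of that knot could only be paired with a copy of the other, which is impossible.

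For (4), let $T$ be a nontrivial torus knot. The roots of $\Delta_T$ are simple and lie on the unit circle. A nonzero invariant isotropic subspace of $H(T)$ would force a repeated root, so $d(T)=2g(T)$. If $nT\#L_1\#\cdots\#L_s\in\SF_{2.5}$ with $n\neq0$ and $g(L_j)<g(T)$, then the copies of $T$ would have to be paired with each other. But they all have the same value of $pq$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cancel}]
Consider the finitely many subspaces $t^aY_y$, for $y$ a seed, and $\Q\,t^a\Om_y$, for $y$ a cable stage. Choose the prime $r$ so large that Lemma~\ref{lem:companion} holds for all seeds and that $\Om_x\neq0$ in $Z_r$. We also require that $\Om_x$ lie in the reduction of one of these subspaces only if it lies in the subspace itself. Let $m$ run through the multiples of $|\Theta|\prod p_j|q_j|$, where the product is over all cable stages.

Apply Proposition~\ref{prop:cable} repeatedly to each summand, with $V=V_\psi$. A stage $y$ occurs $w_y$ times in the result, once for each $a\in\Z/w_y$. In the $a$-th occurrence its longitude acts by $e^{2\pi i\psi(t^a\Om_y)/r}$. The coefficient of the corresponding value of $b$ has one contribution from the cabling that produces $K_y$ and, unless $y$ is a top stage, one from the next cabling. Together with Theorem~\ref{thm:bounded} this gives
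\begin{equation}\label{eq:identity}
\sum_{y\text{ seed}}\ \sum_{a\in\Z/w_y}\Phi_{y,a,m}(\psi)\;-\;2\epsilon m\sum_{y\text{ cable}}\frac{n_y}{w_y}\sum_{a\in\Z/w_y}b\Big(\frac{\psi(t^a\Om_y)}r\Big)=O(1).
\end{equation}
Here $\Phi_{y,a,m}$ is the invariant $\rho_{m/w_y}$ of the $a$-th copy of the seed, together with the term coming from its longitude if it is cabled. By Lemma~\ref{lem:companion}, and because $\Om_y\in Y_y$, the function $\Phi_{y,a,m}$ depends only on the restriction of $\psi$ to the reduction of $t^aY_y$.

Multiply \eqref{eq:identity} by $e^{-2\pi i\psi(\Om_x)/r}$ and average over the finitely many $\psi$. A function that depends only on the restriction of $\psi$ to a subspace not containing $\Om_x$ contributes zero. So all the seeds drop out, for every $m$. By part (2) of Theorem~\ref{thm:separation}, the only terms that remain are those with $t^a\Om_y=\pm\Om_x$, and then $y$ is $x$ or its partner. Since $b$ is even, each such term has the same average
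$$
\hat b=\frac1r\sum_{c\in\Z/r}b(c/r)\,e^{-2\pi ic/r}.
$$
This number is not zero. Indeed, the second difference of the function $c\mapsto b(c/r)$ is the constant $-2/r^2$ plus $2/r$ times the delta function at $0$.

Let $\kappa\geq1$ be the number of $a\in\Z/w_x$ with $t^a\Om_x=\Om_x$. If $x$ has a partner $x'$, then exactly $\kappa$ values of $a$ satisfy $t^a\Om_{x'}=-\Om_x$. Divide by $m$ and let $m\to\infty$. We obtain $\kappa\hat b\,(n_x+n_{x'})=0$ if there is a partner, and $\kappa\hat b\,n_x=0$ if there is none. The second equation is false.
\end{proof}

\section{Alexander modules and Milnor duality}\label{sec:alex}

It remains to prove Theorem~\ref{thm:separation} and Lemma~\ref{lem:alg}. We collect the classical facts that are needed, and translate statements about $\Lambda^2B$ into statements about an algebra of matrices.

For a knot $L$, the space $H(L)$ is dual to $A(L)$ and has dimension $\deg\Delta_L$. The bivector $\om_L$, viewed as a skew form on $H(L)$, is the cup product evaluated on a Seifert surface. It is nonsingular and $t$-invariant by Milnor duality \cite{Mil}. The knot is algebraically slice if and only if $H(L)$ has a $t$-invariant Lagrangian subspace. More precisely, $\SA$ embeds in the Witt group of such structures \cite{Lev}.

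For a connected sum, $A$ and $\om$ are the direct sums of those of the summands. For a cable there is a decomposition \cite{LM2}
\begin{equation}\label{eq:split}
A(J_{p,q})=A(T_{p,q})\oplus\bigoplus_{a=0}^{p-1}t^aA(J),\qquad
\om_{J_{p,q}}=\om_{T_{p,q}}+\sum_{a=0}^{p-1}t^a\om_J ,
\end{equation}
in which $t^p$ acts on $A(J)$ as the meridian of $J$. To see this, note that the infinite cyclic cover is the union of $S\times\mathbb R$ and $p$ copies of the infinite cyclic cover of $E_J$. They are glued along annuli whose cores are null-homologous in the latter. This gives the first formula. The second holds because $S$ and $p$ Seifert surfaces for $J$ form a Seifert surface for $J_{p,q}$.

\begin{proof}[Proof of Lemma~\ref{lem:alg}]
Away from finitely many points, the signature function of $J_{p,q}$ is $\sigma_J(z^p)+\sigma_{T_{p,q}}(z)$ \cite{Lit}. This settles the case $|q|=1$. Let $|q|\ge2$, and let $\zeta$ be a primitive $p|q|$-th root of unity. Choose $\zeta'$ with $\zeta'^{\,q}=1$ and $\zeta'^{\,p}=\zeta^p$. The function $\sigma_J(z^p)$ has the same jump at $\zeta$ as at $\zeta'$. But $\zeta$ is a simple root of $\Delta_{T_{p,q}}$ and $\zeta'$ is not a root, so $\sigma_{T_{p,q}}$ jumps at $\zeta$ and not at $\zeta'$. Hence the sum jumps at one of the two points.

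For the last statement, cancel the torus knot in \eqref{eq:split}. Then $\bigoplus_at^aH(J\#{-J'})$ has a $t$-invariant Lagrangian. This Lagrangian is also $t^p$-invariant, so $p([J]-[J'])=0$.
\end{proof}

Return to the knot $K$ and the solution $W$. Put $A=A(K)$ and $H=H(K)$, and write $\langle\ ,\ \rangle$ for the form $\om_K$. Let $P\subset H$ be the image of the dual space $B^*$. It is $t$-invariant. A bivector $\beta\in\Lambda^2A$ dies in $\Lambda^2B$ exactly when it vanishes on $P$ as a skew form.

\begin{lem}\label{lem:lagr}
The subspace $P$ is Lagrangian.
\end{lem}

\begin{proof}
The image of $\om_K$ in $\Lambda^2B$ is $t$-invariant, so it equals $f(\lambda_K)\in Z$. This is zero because $\lambda_K$ is trivial in $\pi_1M$. Thus $P$ is isotropic. By \cite[Theorem 4.4]{COT}, restated in \cite[Section 5]{CT}, the kernel of $A\to B$ is its own annihilator under the nonsingular Blanchfield form. So that kernel, and hence $P$, has half the dimension of $A$.
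\end{proof}

We identify a bivector $\beta\in\Lambda^2A$ with the self-adjoint endomorphism of $H$ defined by $\beta(u,v)=\langle\beta u,v\rangle$. The action of $t$ on bivectors, which we write as $t\cdot\beta$, becomes conjugation. Let
$$
\SE=\{\alpha\in\operatorname{End}_\Q(H)\mid \alpha P\subset P\}.
$$
This is an algebra, and it is invariant under conjugation by $t$. Since $P=P^\perp$,
\begin{equation}\label{eq:dictionary}
\beta\text{ dies in }\Lambda^2B\quad\Longleftrightarrow\quad\beta\in\SE .
\end{equation}
The advantage of this description is that linear relations in $\Lambda^2B$ can now be multiplied.

By \eqref{eq:split}, the bivector $\om_x$ of a stage $x$ becomes an orthogonal projection $e_x$, whose image is a copy of $H(K_x)$. Every $\beta\in\Lambda^2A(K_x)$ satisfies $\beta=e_x\beta e_x$, and we say that such an endomorphism is \emph{supported} on $e_x$. The projections $t^a\cdot e_x$, for $a\in\Z/w_x$, are mutually orthogonal. Let $E_x$ be their sum. Projections that belong to different summands are orthogonal. If $y$ is a deeper stage than $x$ in the same summand, then $t^a\cdot e_y$ is supported on $t^a\cdot e_x$. By \eqref{eq:dictionary}, the stage $x$ is essential if and only if $E_x\notin\SE$.

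Finally, let $E\in\SE$ be a $t$-invariant orthogonal projection. Then $P$ is the sum of its intersections with $EH$ and $(1-E)H$. Both are isotropic, so $P\cap EH$ is a $t$-invariant Lagrangian of $EH$.

\section{Proof of Theorem~\ref{thm:separation}}\label{sec:proof}

Everything depends on the following observation. It says that a projection which is congruent modulo $\SE$ to two endomorphisms with disjoint supports, both on the same side of it, lies in $\SE$.

\begin{lem}\label{lem:two}
Let $e,u_0,u_1$ be orthogonal projections with $u_0u_1=0$. Suppose that $u_0$ and $u_1$ are both supported on $e$, or both orthogonal to $e$. Let $\beta_i$ be supported on $u_i$. If $e-\beta_0$ and $e-\beta_1$ lie in $\SE$, then $e\in\SE$.
\end{lem}

\begin{proof}
Put $D_i=e-\beta_i$, and note that $\beta_0\beta_1=0$. In the first case $D_0+D_1-D_0D_1=e$. In the second case $D_0D_1=e$.
\end{proof}

\begin{proof}[Proof of part {\rm(1)}]
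By hypothesis there is a bivector $\beta$, supported on $t^a\cdot e_y$, with $\pr(e_x)-\pr(\beta)\in\SE$. Suppose that $w_y$ does not divide $w_x$. Choose a prime power $\nu$ that divides $w_y$ but not $w_x$, and put $\nu_0=\gcd(\nu,w_x)$.

Let $\pr_\nu$ be the projection of $\Lambda^2A$ onto the generalized $1$-eigenspace of $t^\nu$. It is a polynomial in $t^\nu$. All $\nu$-th roots of unity are special, so $\pr_\nu\circ\pr=\pr_\nu$. Therefore $\pr_\nu(e_x)-\pr_\nu(\beta)\in\SE$.

Since $e_x$ is fixed by $t^{w_x}$, the operator $\pr_\nu$ averages it over the subgroup of $\Z/w_x$ generated by $\nu$. That is,
$$
\pr_\nu(e_x)=\frac{\nu_0}{w_x}\,e,\qquad\text{where}\quad e=\sum_{c\in\Z/w_x,\ c\equiv0\ (\nu_0)}t^c\cdot e_x .
$$
Put $\beta_0=(w_x/\nu_0)\pr_\nu(\beta)$. Then $e-\beta_0\in\SE$, and $\beta_0$ is supported on
$$
u_0=\sum_{c\in\Z/w_y,\ c\equiv a\ (\nu)}t^c\cdot e_y .
$$
Now apply $t^{\nu_0}$, which fixes $e$. We get $e-\beta_1\in\SE$, where $\beta_1=t^{\nu_0}\cdot\beta_0$ is supported on $u_1=t^{\nu_0}\cdot u_0$. Since $\nu$ does not divide $\nu_0$, we have $u_0u_1=0$.

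If $x$ and $y$ belong to different summands, then $u_0$ and $u_1$ are both orthogonal to $e$. If they belong to the same summand, then $y$ is deeper than $x$, because $w_y$ does not divide $w_x$. All the exponents $c$ occurring in $u_0$ and $u_1$ are congruent to $a$ modulo $\nu_0$. So both projections are supported on $e$ if $\nu_0$ divides $a$, and both are orthogonal to $e$ otherwise.

Lemma~\ref{lem:two} gives $e\in\SE$. Hence $E_x=\sum_{c=0}^{\nu_0-1}t^c\cdot e$ lies in $\SE$, and $x$ is not essential.
\end{proof}

\begin{proof}[Proof of part {\rm(2)}]
Write $t^a\Om_y=\kappa\,\Om_x$ with $\kappa\in\Q$ nonzero. Projecting to the generalized $1$-eigenspace of $t$ gives
$$
E_y/w_y-\kappa E_x/w_x\in\SE .
$$
So $y$ is essential. Part (1), applied in both directions, shows that $w_x=w_y$. Thus $D=E_y-\kappa E_x$ lies in $\SE$.

If $x$ and $y$ belong to the same summand, then $x=y$, and $\kappa=1$ because $E_x\notin\SE$. Otherwise $E_xE_y=0$, and $D^2-D=(\kappa^2+\kappa)E_x$ lies in $\SE$. Hence $\kappa=-1$ and $E_x+E_y\in\SE$.

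Suppose that $y'\neq y$ is another stage of this second kind. It has the same winding number as $y$, so it belongs to a third summand. Then $E_x=(E_x+E_y)(E_x+E_{y'})$ lies in $\SE$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of part {\rm(3)}]
Let $E$ be the sum of the projections of the two top stages. We have just seen that $E\in\SE$. So $EH$ has a $t$-invariant Lagrangian, and the sum of the two summands is algebraically slice.

Suppose that $\pr(e_x)-\pr(\beta)\in\SE$, where $\beta$ is supported on a third summand. The operator $\pr$ is a polynomial in $t$, so it preserves the property of being supported on a given summand. Multiplying by $E$ gives $\pr(e_x)\in\SE$. This says that $\Om_x=0$, so $x$ is not essential.
\end{proof}

\begin{proof}[Proof of part {\rm(4)}]
If $E_x\in\SE$, then $E_xH$ has a $t$-invariant Lagrangian. With respect to $t^{w_x}$, the space $E_xH$ is the orthogonal sum of $w_x$ copies of $H(K_x)$. Therefore $w_x[K_x]=0$.
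\end{proof}

\begin{proof}[Proof of part {\rm(5)}]
Here $\om_x$ is $t$-invariant, so $\Om_x$ is simply its image in $\Lambda^2B$. The rank of $\Om_x$ is the rank of the form $\langle e_xu,e_xv\rangle$ on $P$.

Put $I=P\cap H(K_x)$. This is a $t$-invariant isotropic subspace of $H(K_x)$. A vector of $H(K_x)$ is orthogonal to $e_xP$ exactly when it lies in $P^\perp=P$. So $e_xP$ is the orthogonal complement $I^\perp$ of $I$ in $H(K_x)$. Hence $\Om_x$ has rank $\dim I^\perp/I\ge d(K_x)$.

On the other hand, $A(K_y)$ is $t$-invariant, so $Y_y$ lies in the image of $\Lambda^2A(K_y)$. Every element of $Y_y$ therefore has rank at most $\deg\Delta_{K_y}$. It follows that $\Om_x\notin Y_y$.
\end{proof}

This completes the proof of Theorem~\ref{thm:separation}, and with it the proofs of Theorems~\ref{thm:main} and~\ref{thm:iterated}.

\begin{thebibliography}{HKL}

\bibitem[APS]{APS} M. F. Atiyah, V. K. Patodi and I. M. Singer, \emph{Spectral asymmetry and Riemannian geometry II}, Math. Proc. Cambridge Philos. Soc. 78 (1975), 405--432.

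\bibitem[CG1]{CG1} A. J. Casson and C. McA. Gordon, \emph{On slice knots in dimension three}, Proc. Sympos. Pure Math. 32, Part 2 (1978), 39--53.

\bibitem[CG2]{CG2} A. J. Casson and C. McA. Gordon, \emph{Cobordism of classical knots}, in: \`A la recherche de la topologie perdue, Progr. Math. 62 (1986), 181--199.

\bibitem[Cha]{Cha} J. C. Cha, \emph{Link concordance, homology cobordism, and Hirzebruch-type defects from iterated $p$-covers}, J. Eur. Math. Soc. 12 (2010), 555--610.

\bibitem[CHH]{CHH} T. D. Cochran, S. Harvey and P. D. Horn, \emph{Higher-order signature cocycles for subgroups of mapping class groups and homology cylinders}, Int. Math. Res. Not. (2012), 3311--3373.

\bibitem[COT]{COT} T. D. Cochran, K. E. Orr and P. Teichner, \emph{Knot concordance, Whitney towers and $L^2$-signatures}, Ann. of Math. 157 (2003), 433--519.

\bibitem[CT]{CT} T. D. Cochran and P. Teichner, \emph{Knot concordance and von Neumann $\rho$-invariants}, Duke Math. J. 137 (2007), 337--379; arXiv:math/0411057.

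\bibitem[CKP]{CKP} A. Conway, M. H. Kim and W. Politarczyk, \emph{Non-slice linear combinations of iterated torus knots}, arXiv:1910.01368.

\bibitem[DPR]{DPR} C. W. Davis, J. Park and A. Ray, \emph{Linear independence of cables in the knot concordance group}, Trans. Amer. Math. Soc. 374 (2021), 4449--4479.

\bibitem[HKL]{HKL} M. Hedden, P. Kirk and C. Livingston, \emph{Non-slice linear combinations of algebraic knots}, J. Eur. Math. Soc. 14 (2012), 1181--1208.

\bibitem[HP]{HP} J. Hom and J. Park, \emph{Ribbon knots and iterated cables of fibered knots}, arXiv:2507.20455.

\bibitem[L\^e]{Le} L\^e D\~ung Tr\'ang, \emph{Sur les n\oe uds alg\'ebriques}, Compositio Math. 25 (1972), 281--321.

\bibitem[Le1]{Lev} J. Levine, \emph{Invariants of knot cobordism}, Invent. Math. 8 (1969), 98--110.

\bibitem[Le2]{Lev2} J. Levine, \emph{Link invariants via the eta invariant}, Comment. Math. Helv. 69 (1994), 82--119.

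\bibitem[Lit]{Lit} R. A. Litherland, \emph{Signatures of iterated torus knots}, Lecture Notes in Math. 722 (1979), 71--84.

\bibitem[LM1]{LM1} C. Livingston and P. Melvin, \emph{Algebraic knots are algebraically dependent}, Proc. Amer. Math. Soc. 87 (1983), 179--180.

\bibitem[LM2]{LM2} C. Livingston and P. Melvin, \emph{Abelian invariants of satellite knots}, Lecture Notes in Math. 1167 (1985), 217--227.

\bibitem[McC]{McC} D. McCullough, \emph{Homeomorphisms which are Dehn twists on the boundary}, Algebr. Geom. Topol. 6 (2006), 1331--1340.

\bibitem[Mil]{Mil} J. Milnor, \emph{Infinite cyclic coverings}, in: Conference on the Topology of Manifolds, Prindle, Weber and Schmidt (1968), 115--133.

\bibitem[Miy]{Miy} K. Miyazaki, \emph{Nonsimple, ribbon fibered knots}, Trans. Amer. Math. Soc. 341 (1994), 1--44.

\bibitem[Ru]{Ru} L. Rudolph, \emph{How independent are the knot-cobordism classes of links of plane curve singularities?}, Notices Amer. Math. Soc. 23 (1976), 410.

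\end{thebibliography}

\end{document}
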